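\documentclass[12pt, leqno, oneside]{amsart}
\usepackage{geometry}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\re{\operatorname{Re}}

\title[Fatou--Bieberbach domains]
{Fatou--Bieberbach domains in complex Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is no injective holomorphic map $\C^2\to\C^2/\Lambda$ if the real span of the discrete group $\Lambda$ contains a complex line. For $n\geq3$ we construct an injective holomorphic map $\C^n\to\C^n/\Lambda$ whenever $\Lambda$ has rank at most $2n-3$. This decides, for every two-dimensional complex Lie group except $\C_*^2$, whether it contains a Fatou--Bieberbach domain.
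\end{abstract}

\maketitle

\section{Introduction}
Put $\C_*=\C\setminus\{0\}$ and let $D(a,r)$ be the open disc with centre $a$ and radius $r$. A \textit{copy of $\C^n$} in an $n$-dimensional complex manifold is an open subset biholomorphic to $\C^n$. Given a discrete subgroup $\Lambda\subset\C^n$, we call a set $\Omega\subset\C^n$ \textit{$\Lambda$-simple} if
$$\Omega\cap(\Omega+\lambda)=\emptyset,\qquad \lambda\in\Lambda\setminus\{0\}.$$
Lifting shows that $\C^n/\Lambda$ contains a copy of $\C^n$ if and only if $\C^n$ contains a $\Lambda$-simple one.

This paper studies which connected complex Lie groups contain a copy of $\C^n$. Compact groups do not, because their invariant volume is finite. For the other groups neither volume nor hyperbolicity gives an obstruction.

The question first arose for Reinhardt domains. Kosi\'nski \cite{Kos} studied proper maps between the non-hyperbolic Reinhardt domains in $\C^2$. For the three groups $\C^2$, $\C\times\C_*$, $\C_*^2$ he showed that none of them maps properly onto a later one. Injective maps behave differently: Kodaira \cite{Kod} found a copy of $\C^2$ in $\C\times\C_*$. Rosay and Rudin \cite{RR,RR2} asked whether there is one in $\C_*^2$, and Nishimura \cite{Nis} had excluded this under additional assumptions. See \cite{FK} for the history.

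The known general results are existence theorems. Every Stein manifold with the density property contains a copy of $\C^n$ \cite{Var}, and non-Runge examples are constructed in \cite{Wol,HKR}. Buzzard and Lu \cite[Theorem 6.1]{BL} found copies of $\C^2$ which avoid a neighbourhood of a lattice. Domains avoiding other periodic sets appear in \cite{DGWX}. In these two papers the domain avoids a fixed set, whereas here it has to avoid its own translates.

Our main result is a non-existence theorem. It needs no assumption on the growth or the Jacobian of the map, and the image need not be Runge. It answers the analogue of the Rosay--Rudin question for every group $\C^2/\Lambda$ other than $\C_*^2$ itself, which remains open. We also show that the obstruction disappears in higher dimensions.

\section{Preliminaries and statement of results}
The real span of a discrete group $\Lambda\subset\C^2$ contains a complex line in exactly two cases. Either $\Lambda$ has rank at least $3$, or it is a lattice in a complex line. In the second case $\C^2/\Lambda=E\times\C$, where $E$ is an elliptic curve.

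\begin{theorem}\label{main}
Let $\Lambda\subset\C^2$ be a discrete subgroup whose real span contains a complex line. Then there is no injective holomorphic map $\C^2\to\C^2/\Lambda$. In particular, $E\times\C$ contains no copy of $\C^2$ for any elliptic curve $E$.
\end{theorem}

This is an analogue of Minkowski's lattice point theorem. For every copy $\Omega\subset\C^2$ of $\C^2$, the difference set $\Omega-\Omega$ contains a non-zero point of each such $\Lambda$. Volume alone cannot explain this, since $E\times\C$ contains products of a disc with $\C$.

\begin{theorem}\label{exist}
Let $n\geq3$ and let $\Lambda\subset\C^n$ be a discrete subgroup of rank at most $2n-3$. Then some polynomial automorphism of $\C^n$ has an attracting fixed point whose basin is $\Lambda$-simple. Hence $\C^n/\Lambda$ contains a copy of $\C^n$.
\end{theorem}

Besides $\C_*^n$, Theorem~\ref{exist} covers groups with large compact subgroups. For example, it applies to $A\times\C^2$ for every compact complex torus $A$ of positive dimension. Thus $E\times\C^2$ contains a copy of $\C^3$, although $E\times\C$ contains no copy of $\C^2$. It also follows that a projective manifold containing a copy of $\C^n$ can have an arbitrary Albanese variety: take $A\times\mathbb P^2$.

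The two theorems lead to the following classification.

\begin{theorem}\label{groups}
Let $G$ be a connected complex Lie group of dimension $n\geq2$.
\begin{enumerate}[(a)]
\item If $G$ is not abelian, then it contains a copy of $\C^n$.
\item Let $n=2$ and $G\not\cong\C_*^2$. Then $G$ contains a copy of $\C^2$ if and only if it is non-abelian or isomorphic to $\C^2$ or $\C\times\C_*$.
\end{enumerate}
\end{theorem}

We recall the facts from one variable that will be used. A holomorphic function $f$ has a \textit{sheet of radius $R$ at $u$} if it has a holomorphic right inverse on $D(f(u),R)$ which sends $f(u)$ to $u$.

\begin{enumerate}
\item[(A)] Given three discs with disjoint closures, a non-constant entire function has a holomorphic right inverse on at least one of them. This is Ahlfors' islands theorem \cite[Chapter 5]{Hay}, \cite{Ber}. For polynomials it follows by counting critical points.
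\item[(B)] If $f$ is holomorphic on $D(u,\delta)$ and omits a lattice $\Gamma\subset\C$, then $|f'(u)|\leq C_\Gamma/\delta$. This follows from Bloch's theorem.
\item[(C)] Let $g$ be holomorphic on $D(u,\delta)$, with $|g|>1$ and $\log|g(u)|\leq K$. Then $|g'/g|\leq CK/\delta$ on $D(u,\delta/2)$, by Harnack's inequality.
\item[(D)] If $\kappa\neq0$ and $|f'-\kappa|\leq|\kappa|/2$ on $D(u,\delta)$, then $f$ has a sheet of radius $\delta|\kappa|/2$ at $u$, by Rouch\'e's theorem.
\item[(E)] If $L$ is continuous, increasing and tends to infinity, then $L(r+1/L(r))\leq2L(r)$ for some arbitrarily large $r$. This is Borel's lemma \cite[Lemma 2.4]{Hay}.
\end{enumerate}

The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{Proofs}
The first lemma shows that large graphs escaping to the boundary of a simple copy of $\C^2$ have a $\Lambda$-invariant limit.

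\begin{lemma}\label{limit}
Let $\Omega\subset\C^2$ be a $\Lambda$-simple copy of $\C^2$, and let $(a,b)$ be linear coordinates with $a(\Lambda)\neq\{0\}$. Let $f_j$ be holomorphic on $D(a_j,R_j)$, where $R_j\to\infty$, and let $\lambda_j\in\Lambda$. Assume that
\begin{enumerate}[(i)]
\item the points $(a_j,f_j(a_j))$ form a bounded sequence;
\item the graph of $f_j$ lies in $\Omega+\lambda_j$;
\item for every $\rho>0$ and every compact $K\subset\Omega$, the graph of $f_j$ over $D(a_j,\rho)$ misses $K+\lambda_j$ for large $j$.
\end{enumerate}
Then there is an entire function $f$ whose graph misses $\Omega$ and which satisfies
\begin{equation}\label{inv}
f(\zeta+a(\lambda))=f(\zeta)+b(\lambda),\qquad \zeta\in\C,\ \lambda\in\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Put $U=\Omega+\Lambda$. This is a disjoint union of translates of $\Omega$. By (ii) and (iii), each compact subset of $U$ misses the graph of $f_j$ for large $j$.

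By Picard's theorem, $a$ omits at most one value on $\Omega$. Since $a(\Lambda)$ is infinite, $U$ meets every line $\{a=\zeta\}$. So near each $\zeta$ the functions $f_j$ eventually omit a fixed disc. By Montel's theorem and (i), a subsequence converges locally uniformly to an entire function $f$. The graph of $f$ misses the open set $U$.

For $\lambda\neq0$ write $f^\lambda(\zeta)=f(\zeta-a(\lambda))+b(\lambda)$. The graph of $f^\lambda$ is the $\lambda$-translate of the graph of $f$, so it also misses $U$. By (ii), the graph of $f_j$ is disjoint from its $\lambda$-translate. Hurwitz's theorem therefore shows that $f^\lambda-f$ either vanishes identically or has no zeros.

In the second case the function
$$\frac{b-f(a)}{f^\lambda(a)-f(a)}$$
is holomorphic on $\Omega\cong\C^2$ and omits $0$ and $1$. It is then constant, which is impossible because $\Omega$ is open. Hence $f^\lambda=f$.
\end{proof}

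\begin{proposition}\label{three}
If $\Lambda\subset\C^2$ has rank at least $3$, then there is no $\Lambda$-simple copy of $\C^2$.
\end{proposition}

\begin{proof}
Passing to a subgroup, we may assume that the rank is $3$. Choose linear coordinates in which the real span of $\Lambda$ is $W=\{\re a=0\}$. Suppose that $\Omega$ is a $\Lambda$-simple copy of $\C^2$. Take a proper embedding $\gamma:\C\to\Omega$ such that $a\circ\gamma$ is not constant.

For each $j$ apply (A) to three distant discs of radius $j$, centred on $i\R$ and disjoint from $a(\gamma(D(0,j)))$. We obtain a graph over one of them which lies in $\gamma(\C\setminus D(0,j))$. The point of this graph over the centre belongs to $W$. Since $W/\Lambda$ is compact, translation by a suitable $\lambda_j\in\Lambda$ brings this point into a fixed bounded set.

The translated graphs satisfy the assumptions of Lemma~\ref{limit}, so there is an entire $f$ satisfying \eqref{inv}. In particular $a$ is injective on $\Lambda$. Thus $a(\Lambda)$ is a subgroup of $i\R$ of rank $3$, and so it is dense in $i\R$. The function $f'$ is invariant under $a(\Lambda)$, hence constant. Now \eqref{inv} says that $\Lambda$ lies in a complex line, a contradiction.
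\end{proof}

For $E\times\C$ the same choice of graphs would have to be made over discs tending to infinity, and the compactness would be lost. We shall use graphs over the other coordinate instead. The plan is to show that an entire curve in $\Omega$ has little area over a bounded part of $\C$, and to compare this with a lower bound from Jensen's formula.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{three} we may assume that $\Lambda=\Gamma\times\{0\}$, where $\Gamma\subset\C$ is a lattice. Denote the coordinates by $(s,t)$ and put $E=\C/\Gamma$. Suppose that $\Phi:\C^2\to\Omega$ is a biholomorphism onto a $\Lambda$-simple domain.

First note that
\begin{equation}\label{onto}
t(\Omega)=\C.
\end{equation}
Indeed, if $t$ omitted $t_0$, then $(s,\log(t-t_0))$ would map $\Omega$ biholomorphically onto a $(\Gamma\times2\pi i\Z)$-simple domain. This contradicts Proposition~\ref{three}.

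\medskip
\noindent\textit{Step 1. Choice of two curves.}
We may assume that $t\circ\Phi$ depends on the second variable. For $k\in\mathbb N$ choose $u_k\in(k,k+1)$ such that $t(\Phi(u_k,\cdot))$ is not constant. Then choose $v_k$ with $\log|t(\Phi(u_k,v_k))|\geq e^k$, and an entire function $p$ with $p(u_k)=v_k$. Put
$$\gamma(u)=\Phi(u,p(u)),\qquad \gamma_0(u)=\Phi(u,p(u)+v_0),$$
where $v_0\neq0$ is so small that $t\circ\gamma_0$ is not constant. These are proper embeddings of $\C$ into $\Omega$ with disjoint images. Write
$$T=t\circ\gamma,\qquad m(r)=\max_{|u|\leq r}\log|T(u)|.$$
For large $r$ we have
\begin{equation}\label{fast}
m(r)\geq e^{r-2}.
\end{equation}

\medskip
\noindent\textit{Step 2. A change of coordinates.}
By (A), the function $t\circ\gamma_0$ has a right inverse on $D(b,|b|/2)$ for all sufficiently large $|b|$. Otherwise three of the exceptional discs would have disjoint closures. Thus there are holomorphic functions $\sigma_b$ on these discs with $(\sigma_b(t),t)\in\gamma_0(\C)$.

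Suppose that $\sigma_a-\sigma_b$ takes a value in $\Gamma$. Since $\Omega$ is simple, the two corresponding points of $\Omega$ coincide. Since $\gamma_0$ is injective, the two right inverses then coincide, so $\sigma_a=\sigma_b$ on their common domain. In all other cases (B) applies. Hence
\begin{equation}\label{par}
|\sigma_a'(t)-\sigma_b'(t)|\leq C/|t|,\qquad t\in D(a,|a|/4)\cap D(b,|b|/4).
\end{equation}

Take a locally finite family of discs $D(a,|a|/4)$ with bounded overlap. Take also smooth functions $\chi_a\geq0$ supported in them, such that $|\nabla\chi_a|\leq C/|a|$ and $\sum\chi_a=1$ outside a compact set. Put $\varphi=\sum\chi_a\sigma_a'$. By \eqref{par},
$$|\partial\varphi/\partial\bar t|\leq C(1+|t|)^{-2}.$$
The Cauchy transform $\psi$ of $\partial\varphi/\partial\bar t$ is therefore $O(|t|^{-1}\log|t|)$ at infinity, and $\varphi-\psi$ is entire. Let $h$ be a primitive of $\varphi-\psi$.

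The automorphism $(s,t)\mapsto(s-h(t),t)$ commutes with $\Lambda$ and preserves $t$. We replace $\Omega$, $\gamma$, $\gamma_0$ by their images under it. Using \eqref{par} once more, we get a number $M_0\geq e$ such that the new functions $\sigma_b$ satisfy
\begin{equation}\label{slope}
|\sigma_b'(b)|\leq C\,\frac{\log|b|}{|b|},\qquad |b|\geq M_0.
\end{equation}
From now on put $S=s\circ\gamma$. We claim that
\begin{equation}\label{ext}
M_0<|T|\leq e^K\ \text{ on }D(u,\delta)\quad\Longrightarrow\quad |S'(u)|\leq CK^2/\delta.
\end{equation}
By (C), $|T'/T|\leq CK/\delta$ on $D(u,\delta/2)$. So $T$ maps $D(u,c\delta/K)$ into $D(b,|b|/2)$, where $b=T(u)$. On this small disc $S-\sigma_b\circ T$ omits $\Gamma$, because $\Omega$ is simple and $\gamma$, $\gamma_0$ have disjoint images. By (B) and \eqref{slope},
$$|S'(u)|\leq CK/\delta+|\sigma_b'(b)|\,|T'(u)|\leq CK^2/\delta.$$

\medskip
\noindent\textit{Step 3. For every $M$ there is $R(M)$ such that $S$ has no sheet of radius $R(M)$ at any point where $|T|\leq M$.}

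Suppose not. Then there are points $u_j$ with $T(u_j)$ bounded, and right inverses $g_j$ of $S$ on $D(S(u_j),R_j)$, where $R_j\to\infty$ and $g_j(S(u_j))=u_j$. We show that they can be chosen so that
\begin{equation}\label{escape}
\inf\{|g_j(\zeta)|:\ |\zeta-S(u_j)|<\rho\}\to\infty\qquad\text{for every }\rho>0.
\end{equation}

If $S$ is affine, it suffices to choose $u_j\to\infty$ with $|T(u_j)|\leq1$. This is possible because $T$ is transcendental.

If $S$ is not affine, then \eqref{escape} is automatic. Otherwise, along a subsequence, there would be bounded points $u_j'=g_j(\zeta_j)$ with $|\zeta_j-S(u_j)|<\rho$. By Koebe's theorem, $S$ would be injective on the discs with centres $u_j'$ and radii $(R_j-\rho)/(4|S'(u_j')|)$. These radii tend to infinity, so $S$ would be affine.

The graphs of $T\circ g_j$ lie in $\gamma(\C)$. Translate them by elements of $\Lambda$ so that their centres stay bounded. By \eqref{escape} and the properness of $\gamma$, Lemma~\ref{limit} applies with $(a,b)=(s,t)$. It gives a $\Gamma$-periodic entire function whose graph misses $\Omega$. This function is constant, which contradicts \eqref{onto}.

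\medskip
\noindent\textit{Step 4. For large $r$ and $0<\varepsilon\leq1$,}
\begin{equation}\label{growth}
\max_{|u|\leq r}|S'(u)|\leq C\,m(r+\varepsilon)^2/\varepsilon.
\end{equation}

We may assume that $S$ is not constant. As in Zalcman's lemma, let $u_0$ maximize $(r+\varepsilon-|u|)|S'(u)|$ on $\overline{D(0,r+\varepsilon)}$. Put
$$\delta=(r+\varepsilon-|u_0|)/2,\qquad Q=\delta|S'(u_0)|.$$
Then $|S'|\leq2|S'(u_0)|$ on $D(u_0,\delta)$. The Schwarz lemma gives $|S'-S'(u_0)|\leq|S'(u_0)|/2$ on $D(u_0,\delta/6)$. By (D), $S$ has a sheet of radius $Q/24$ at every point of $D(u_0,\delta/12)$.

If $Q/24\geq R(M_0)$, then $|T|>M_0$ on that disc by Step 3, and \eqref{ext} gives $Q\leq Cm(r+\varepsilon)^2$. For smaller $Q$ this inequality is trivial. Since $\varepsilon|S'(u)|\leq2Q$ for $|u|\leq r$, we obtain \eqref{growth}.

\medskip
\noindent\textit{Step 5. An upper bound for the area.}
Let $dA$ be Lebesgue measure and put
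$$A_M(\rho)=\int_{\{|T|\leq M\}}|S'(u)|^2\log^+\frac{\rho}{|u|}\,dA(u).$$
Apply (E) to $\log m$. For the resulting large radii $r$ write
$$L=\log m(r),\qquad \varepsilon=\frac1{4L}.$$
Then $m(r+4\varepsilon)\leq e^{2L}$, and $r\leq L+2$ by \eqref{fast}. We claim that for every fixed $M$,
\begin{equation}\label{upper}
A_M(r+\varepsilon)\leq CL^7.
\end{equation}

Again we may assume that $S$ is not constant. By \eqref{growth}, $|S'|<B:=e^{5L}$ on $\overline{D(0,r+3\varepsilon)}$. Jensen's formula shows that $S'$ has at most $CrL/\varepsilon\leq CL^3$ zeros $a_i$ in $D(0,r+2\varepsilon)$. Put
$$\delta(u)=\min\{\varepsilon,\ \min_i|u-a_i|\}.$$

Suppose that $|u|\leq r+\varepsilon$, $|T(u)|\leq M$ and $|S'(u)|\geq1$. Applying (C) to $B/S'$, we get $|S''/S'|\leq CL/\delta(u)$ on $D(u,\delta(u)/2)$. By (D), $S$ has a sheet of radius $c\,\delta(u)|S'(u)|/L$ at $u$. Step 3 now gives
$$|S'(u)|\leq CL/\delta(u).$$
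Consequently, on the whole set $\{|u|\leq r+\varepsilon,\ |T|\leq M\}$,
$$|S'(u)|^2\leq \frac{CL^2}{\varepsilon^2}+\sum_i\min\Big\{B^2,\frac{CL^2}{|u-a_i|^2}\Big\}.$$
The first term has integral at most $CL^6$ over $D(0,r+\varepsilon)$. Each term of the sum has integral at most $CL^2(\log B+\log r)\leq CL^3$. So the total is at most $CL^6$.

The weight $\log^+((r+\varepsilon)/|u|)$ is at most $CL$ for $|u|\geq1$, and the unit disc contributes $O(\log r)$ to $A_M$. This proves \eqref{upper}.

\medskip
\noindent\textit{Step 6. A lower bound for the area.}
Let
$$\mathcal T(\rho)=\frac1{2\pi}\int_0^{2\pi}\log^+|T(\rho e^{i\theta})|\,d\theta.$$
We show that for some $M$ and all large $\rho$,
\begin{equation}\label{lower}
\mathcal T(\rho)\leq C\big(A_M(\rho)+\log\rho\big).
\end{equation}

The quotient map sends $\Omega$ biholomorphically onto a domain $\Omega'\subset E\times\C$. By Picard's theorem $\Omega'$ projects onto $E$. Since $E$ is compact, there are finitely many smooth real functions $\chi_i$ on $E$, points $t_i\in\C$ and $\eta>0$ such that
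$$\sum\chi_i^2=1,\qquad \operatorname{supp}\chi_i\times\overline{D(t_i,\eta)}\subset\Omega'.$$
Choose smooth, radial, compactly supported functions $\beta,\beta_0\geq0$ on $\C$ with equal integrals. We require that $\beta\geq1$ on $D(0,1+\max|t_i|)$ and that $\beta_0$ is supported in $D(0,\eta)$. The radial equation $G_{t\bar t}=\beta-\beta_0$ has a smooth solution with compact support. Put
$$\Theta(s,t)=\sum_i\chi_i(s)^2G(t-t_i),$$
and choose $M\geq1$ so that $\Theta$ is supported in $E\times D(0,M)$. Then
$$(\Theta\circ\gamma)_{u\bar u}=\Theta_{t\bar t}|T'|^2+2\re\big(\Theta_{s\bar t}S'\overline{T'}\big)+\Theta_{s\bar s}|S'|^2.$$
We estimate the middle term by the Cauchy--Schwarz inequality and obtain
\begin{equation}\label{lap}
(\Theta\circ\gamma)_{u\bar u}\geq\Big(\mathbf 1_{\{|T|\leq1\}}-\frac{\mathbf 1_{\{|T|\leq M\}}}{2M^2}\Big)|T'|^2-C\,\mathbf 1_{\{|T|\leq M\}}|S'|^2-q,
\end{equation}
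where $q=\sum_i\chi_i(S)^2\beta_0(T-t_i)|T'|^2$. If $q(u)\neq0$, then $\gamma(u)$ lies in a fixed compact subset of $\Omega$. Since $\gamma$ is proper, $q$ has compact support.

Integrate \eqref{lap} against $\log^+(\rho/|u|)\,dA$. The left side gives $O(1)$ by Jensen's formula, because $\Theta$ is bounded. The term $q$ gives $O(\log\rho)$. For fixed $K>0$, Jensen's formula for $T-w$, integrated over $|w|\leq K$, yields
$$\int_{\{|T|\leq K\}}|T'|^2\log^+\frac\rho{|u|}\,dA=\pi K^2\,\mathcal T(\rho)+O(1).$$
So the first term on the right of \eqref{lap} gives $\frac\pi2\mathcal T(\rho)+O(1)$. This proves \eqref{lower}.

\medskip
We can now conclude. For the radii of Step 5, the Poisson inequality together with \eqref{lower} and \eqref{upper} gives
$$e^L=m(r)\leq\frac{2r+\varepsilon}{\varepsilon}\,\mathcal T(r+\varepsilon)\leq CL^9.$$
This is false for large $L$.
\end{proof}

We turn to Theorem~\ref{exist}. The domain will lie in a tube of linearly growing radius around a polynomial curve. Thin basins of attraction are classical (see \cite{RR,BH}), and the one below comes from a shift-like map in the sense of \cite{BP}.

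\begin{lemma}\label{basin}
For $n\geq2$ consider the automorphism
$$F(u_0,\ldots,u_{n-1})=\big(u_1/2,\ldots,u_{n-1}/2,\ u_0/2+u_1^2\big).$$
The basin $\mathcal B$ of its fixed point $0$ is a copy of $\C^n$, and $|u_j|\leq C(1+|u_0|)$ on $\mathcal B$ for $j\geq1$.
\end{lemma}

\begin{proof}
The eigenvalues of $F'(0)$ have modulus $1/2$, so $\mathcal B\cong\C^n$ by \cite[Theorem 9.1]{RR}. Let $u\in\mathcal B$ and let $x_k$ be the first coordinate of $F^k(u)$. Then
$$F^k(u)=(x_k,2x_{k+1},\ldots,2^{n-1}x_{k+n-1}),\qquad 2^{n-1}x_{k+n}=x_k/2+4x_{k+1}^2.$$
The number $M=\sup_{k\geq1}|x_k|$ is finite, and the recurrence gives $4M^2\leq2^nM+|x_0|$. Hence $M\leq2^n+|u_0|^{1/2}$. Finally, $|u_j|=2^j|x_j|\leq 2^jM$ for $j\geq1$.
\end{proof}

The curve is found by a Borel--Cantelli argument of the kind used in metric Diophantine approximation.

\begin{lemma}\label{curve}
Let $n\geq3$ and let $\Lambda\subset\C^n$ be discrete of rank $2n-3$. Then there are a linear form $\xi$ on $\C^n$, a polynomial map $P:\C\to\C^n$ with $\xi(P(z))=z$, and $c>0$ such that
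\begin{equation}\label{sep}
|P(z+\xi(\lambda))-P(z)-\lambda|\geq c\,\big(1+|z|+|z+\xi(\lambda)|\big)
\end{equation}
for all $z\in\C$ and $\lambda\in\Lambda\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $W$ be the real span of $\Lambda$. Since $\dim_\R W\geq2$, almost every $\xi$ maps $W$ onto $\C$. The forms of norm at most $1$ with $|\xi(\lambda)|<|\lambda|^{-n}$ make up a set of measure $O(|\lambda|^{-2n-2})$, and these measures are summable over $\Lambda\setminus\{0\}$. So we may fix $\xi$ with $\xi(W)=\C$ and
\begin{equation}\label{dioph}
|\xi(\lambda)|\geq c|\lambda|^{-n},\qquad \lambda\in\Lambda\setminus\{0\}.
\end{equation}
The kernel of $\xi|_W$ has real dimension $2n-5$. Therefore
\begin{equation}\label{count}
\#\{\lambda\in\Lambda:\ |\xi(\lambda)|\leq2R,\ |\lambda|\leq N\}\leq CR^2N^{2n-5},\qquad N\geq R\geq1.
\end{equation}

Put $H=\ker\xi$, choose $e$ with $\xi(e)=1$, and set $d=4n^2+5n+3$. For $p=(p_1,\ldots,p_d)$ in the closed unit ball of $H^d$ define
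$$P(z)=ze+\sum_{j=1}^dz^jp_j.$$
For $\lambda\neq0$ write $\mu=\xi(\lambda)$ and
$$F_\lambda(z)=P(z+\mu)-P(z)-\lambda\in H.$$
For $R=1,2,4,\ldots$ let
$$Z(\lambda,R)=\{z:\ R\leq1+|z|+|z+\mu|\leq2R\}.$$
Let $\mathcal E(\lambda,R)$ be the compact set of those $p$ for which $|F_\lambda|\leq R$ somewhere on $Z(\lambda,R)$. We shall prove that the measures of all these sets have a finite sum.

Assume that $\mathcal E(\lambda,R)\neq\emptyset$, and put $V=|\mu|R^{d-2}$. The bounds for $P'$ and $P''$ on $D(0,4R)$ give
\begin{equation}\label{size}
|\mu|\leq2R,\qquad |\lambda|\leq CR(V+1),\qquad |F_\lambda'|\leq CV\ \text{ on }D(0,2R).
\end{equation}
With $z'=z+\mu$ we have the identity
$$\mu z^{d-1}=(z'^d-z^d)-z'(z'^{d-1}-z^{d-1}),$$
and a similar one holds for $\mu z'^{d-1}$. Together with $z'-z=\mu$, they show that
\begin{equation}\label{sens}
\max_{1\leq j\leq d}|z'^j-z^j|\geq cV,\qquad z\in Z(\lambda,R).
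\end{equation}

Suppose first that $V\geq1$. Choose an $(R/V)$-dense subset of $Z(\lambda,R)$ with at most $CV^2$ points. If $p\in\mathcal E(\lambda,R)$, then by \eqref{size} we have $|F_\lambda(z)|\leq CR$ at one of these points. For fixed $z$, the vector $F_\lambda(z)$ is affine in $p$, and the coefficient of $p_j$ is $z'^j-z^j$. By \eqref{sens}, the inequality $|F_\lambda(z)|\leq CR$ holds on a set of parameters of measure at most $C(R/V)^{2n-2}$. Thus
$$\operatorname{vol}\mathcal E(\lambda,R)\leq CR^{2n-2}V^{4-2n}.$$
By \eqref{count} and \eqref{size}, at most $CR^{2n-3}2^{i(2n-5)}$ of the relevant vectors $\lambda$ satisfy $2^i\leq V<2^{i+1}$. Their total contribution is at most $CR^{4n-5}2^{-i}$. So the vectors with $V\geq R^{4n}$ contribute at most $CR^{-5}$, which is summable over $R$.

Suppose next that $V<R^{4n}$. Then $|\lambda|\leq CR^{4n+1}$, and \eqref{dioph} gives
$$V\geq cR^{d-2-n(4n+1)}=cR^{4n+1}.$$
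Hence $R$ and $\lambda$ are bounded, so there are only finitely many such pairs. This proves the summability. Consequently almost every $p$ lies in only finitely many of the sets $\mathcal E(\lambda,R)$.

Finally, if $F_\lambda(z)=0$, then $p_1$ is a holomorphic function of $(z,p_2,\ldots,p_d)$. Since $\dim H\geq2$, such parameters $p$ form a null set. So for almost every $p$ none of the maps $F_\lambda$ has a zero.

Fix $p$ with both properties. Inequality \eqref{sep} holds with $c=1/2$ on $Z(\lambda,R)$ whenever $p\notin\mathcal E(\lambda,R)$. On the finitely many remaining sets it holds with a smaller constant, by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Enlarging $\Lambda$, we may assume that its rank is $2n-3$. Take $\xi$, $P$, $c$ from Lemma~\ref{curve}, and a linear isomorphism $\iota:\C^{n-1}\to\ker\xi$. Then
$$\Psi(z,y)=P(z)+\iota(y),\qquad (z,y)\in\C\times\C^{n-1},$$
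is a polynomial automorphism of $\C^n$. By Lemma~\ref{basin} we may scale $\iota$ so that $|\iota(y)|\leq\frac c3(1+|z|)$ for $(z,y)\in\mathcal B$.

Suppose that $\Psi(z',y')=\Psi(z,y)+\lambda$ for two points of $\mathcal B$ and some $\lambda\in\Lambda\setminus\{0\}$. Applying $\xi$ gives $z'=z+\xi(\lambda)$. Hence
$$|P(z')-P(z)-\lambda|=|\iota(y)-\iota(y')|<c\,(1+|z|+|z'|),$$
contrary to \eqref{sep}. So $\Psi(\mathcal B)$ is $\Lambda$-simple. It is an attracting basin of $\Psi\circ F\circ\Psi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
(a) By a theorem of Morimoto \cite{Mor}, $G$ has a closed, connected, central complex subgroup $G_0$ such that $G_1=G/G_0$ is Stein. Since $G$ is not abelian, $k:=\dim G_1\geq2$.

The group $G_1$ is not isomorphic to $\C_*^k$. Indeed, the adjoint representation of $G$ factors through $G_1$ and is trivial on the Lie algebra of $G_0$. If $G_1$ were $\C_*^k$, this representation would also be trivial on the quotient algebra. It would then be both unipotent and diagonalizable, hence trivial, and $G$ would be abelian.

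By a theorem of Matsushima \cite{Mat}, $G_1$ is biholomorphic to the product of a vector space and a reductive subgroup. Taking the big Bruhat cell in that subgroup, we find an open subset of $G_1$ biholomorphic to $\C^a\times\C_*^{k-a}$ with $a\geq1$. Repeated use of Kodaira's embedding $\C^2\to\C\times\C_*$ gives a copy of $\C^k$ in $G_1$.

By Grauert's Oka principle \cite{Gra}, the principal bundle $G\to G_1$ is holomorphically trivial over this copy. Thus $G$ contains an open subset biholomorphic to $\C^k\times G_0$. If $n=2$, then $G_0$ is trivial and we are done. If $n\geq3$, then $\C^k\times G_0=\C^n/\Lambda$ with $\Lambda$ of rank at most $2(n-k)\leq2n-4$, so Theorem~\ref{exist} applies.

(b) By (a) it remains to consider $G=\C^2/\Lambda$. Ranks $0$ and $1$ give $\C^2$ and $\C\times\C_*$, both of which contain a copy of $\C^2$. A group of rank $2$ which spans $\C^2$ over $\C$ gives the excluded case $\C_*^2$. All other groups are covered by Theorem~\ref{main}.
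\end{proof}

\section{Remarks on Reinhardt domains and the remaining cases}

\begin{corollary}
Let $D\subset\C^n$, $n\geq2$, be a pseudoconvex Reinhardt domain other than $\C_*^2$. Then $D$ contains a copy of $\C^n$ if and only if $\log D=\R^n$.
\end{corollary}

\begin{proof}
If $\log D\neq\R^n$, then this convex set lies in a half-space. So some function $\sum\alpha_j\log|z_j|$ with $\alpha\neq0$ is bounded above on $D\cap\C_*^n$. It extends to a plurisubharmonic function on $D$ which is bounded above and is constant on no open set. This excludes a copy of $\C^n$.

If $\log D=\R^n$, then $D$ is a product of factors $\C$ and $\C_*$. The claim follows from Theorem~\ref{exist} for $n\geq3$ and from Kodaira's example for $n=2$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{exist} shows that an automorphism of $\C^n$ maps the whole Reinhardt domain $\Delta=\{|y|<1+|z|\}$ onto a $\Lambda$-simple set. For $n=2$ this is impossible for every non-trivial $\Lambda$. Indeed, if $\Psi$ were such an automorphism and $\lambda\in\Lambda\setminus\{0\}$, then $\zeta\mapsto\Psi^{-1}(\Psi(\zeta,0)+\lambda)$ would be a non-constant entire curve outside $\Delta$. But $1/y$ and $z/y$ are bounded on any such curve, so it is constant.
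\end{remark}

\begin{remark}
Two questions are not settled here.

The first is the original question of Rosay and Rudin for $\C_*^2$. Lemma~\ref{limit} holds for this group. What is missing is a substitute for Step 2, where the compact fibres of $E\times\C\to\C$ allowed a single automorphism to make $s$ grow slowly.

The second is whether $\C^n/\Lambda$ can contain a copy of $\C^n$ when $n\geq3$ and $\Lambda$ has rank $2n-2$ or $2n-1$. For these ranks the series in the proof of Lemma~\ref{curve} diverges.
\end{remark}

\end{document}
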